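\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\val}{\mathsf{val}}

\title{Parallel Repetition for Multiplayer Games with Independent Sources}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Raz's theorem bounds the value of a repeated two-player game at a rate that does not depend on the number of questions. Exponential decay was recently proved for all multiplayer games, but the rate depends on the number of questions, and in general it must.

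We remove this dependence, for any number of players and any predicate, whenever the questions are assembled from independent random variables according to a bounded pattern. The basic example is a game played on the forehead, where player $p$ sees all of $k$ independent variables except the $p$-th. If such a game $\cG$ has answers of total length $s$ and value at most $1-\eps$, we prove that
\[
\val(\cG^{\otimes n})\le \exp\big(-c_k\,\eps^2(\eps^2/s)^{k2^{k-1}}\,n\big),
\]
together with the corresponding concentration bound. We also show that the exponent of $s$ must grow exponentially with $k$. Thus, for a small fixed gap, the number of repetitions needed on the forehead is $s^{2^{\Theta(k)}}$, whereas $O(s)$ repetitions suffice for two players.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A $k$-player game $\cG$ is played by a verifier and $k$ players who cannot communicate. The verifier draws $k$ questions from a known joint distribution and gives one to each player. Player $p$ returns an answer from a finite set $A_p$, and the verifier accepts or rejects. The value $\val(\cG)$ is the largest acceptance probability that the players can achieve. We say that $\cG$ has \emph{answer length} $s\ge1$ if $\sum_p\log_2|A_p|\le s$. In the repeated game $\cG^{\otimes n}$, the verifier runs $n$ independent copies of $\cG$. Each player receives all of their $n$ questions before answering, and every copy must be won.

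For two players, Raz's theorem~\cite{Raz98}, as sharpened by Holenstein~\cite{Hol09}, states that
\begin{equation}\label{eq:raz}
\val(\cG)\le1-\eps\quad\Longrightarrow\quad\val(\cG^{\otimes n})\le\exp\big(-\Omega(\eps^3n/s)\big).
\end{equation}
Rao proved a concentration version~\cite{Rao11}, and Feige and Verbitsky showed that the dependence on $s$ cannot be dropped~\cite{FV02}. The number of questions does not appear in~\eqref{eq:raz}, and the applications rely on this. In a probabilistically checkable proof, the question set grows with the input while $\eps$ and $s$ stay fixed, and a constant number of repetitions has to suffice.

For three or more players, the only general bound was for a long time that of Verbitsky~\cite{Ver96}, which comes from the density Hales--Jewett theorem. Exponential decay was then proved for the GHZ game~\cite{BKM23}. Bhangale, Braverman, Khot, Liu and Minzer~\cite{BBKLM25} extended this to three-player XOR games whose questions have no nontrivial embedding into $\mathbb Z$, and Braverman and Minzer~\cite{BM26} extended it to all XOR games. Finally, Gemini~\cite{Gem26} proved that every game of value less than $1$ satisfies $\val(\cG^{\otimes n})\le e^{-c(\cG)n}$. See Mittal's exposition~\cite{Mit26}.

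In these results the rate depends on the question set. Gemini also showed that for $k\ge4$ such a dependence is unavoidable, even when $\eps$ and $s$ are constant (see~\cite[Remark 1.2]{Mit26}). A multiplayer analogue of~\eqref{eq:raz} can therefore hold only for special question distributions. It is known for games with independent questions~\cite{CWY15}, for anchored games~\cite{BVY17}, and for the expanding games of Dinur, Harsha, Venkat and Yuen~\cite{DHVY17}. All of these rely on the connectivity of one graph, in which two question tuples are adjacent if they differ in the question of a single player.

In the number-on-forehead model~\cite{CFL83}, this graph has no edges at all, because any two players together see the whole input. For $k\ge3$ these distributions are not even pairwise-connected, which is the case singled out in~\cite{BBKLM25} as the most difficult for the analytic approach. When the foreheads are independent, exponential decay follows from the method of H\k{a}z\l a, Holenstein and Rao~\cite{HHR16}, but at a rate that tends to zero as the number of questions grows.

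\medskip
In this paper we prove a bound independent of the question size for these games and for a much larger family. On the forehead, we also determine how the bound depends on the answer length.

\subsection{Sources and Patterns}

\begin{definition}[Source game]\label{def:source}
A \emph{source game} has $m$ independent random variables $u_1,\dots,u_m$, called sources. Source $u_j$ has an arbitrary distribution $\mu_j$ on a finite set. Player $p$ receives $u_{S_p}=(u_j)_{j\in S_p}$ for a fixed set $S_p\subseteq[m]$. The answers $a=(a_p)_p$ earn a payoff $w(u,a)\in[0,1]$, and the value is the largest expected payoff. The game has \emph{rank} $r\ge1$ if $|S_p|\le r$ for all $p$.

A \emph{forehead game} is a source game with $m=k\ge2$ and $S_p=[k]\setminus\{p\}$.
\end{definition}

Whenever we write $\val(\cG^{\otimes n})$, the payoff is a predicate, that is, it takes values in $\{0,1\}$.

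Many verifiers first choose one of several tests, and the players do not know which test was chosen or which variables they are looking at. The next definition allows this.

\begin{definition}[Pattern]\label{def:pattern}
A \emph{pattern} $\Pi$ consists of an integer $m\ge1$, a distribution $\nu$ on a finite set of \emph{headers}, and, for each header $h$ and player $p$, a label $\lambda_p(h)$ and a sequence $\sigma_p(h)$ of distinct elements of $[m]$.

A game \emph{has pattern $\Pi$} if it has the following form, for some distribution $\mu$ on a finite set $\Sigma$ and some predicate $V$. The verifier draws $h\sim\nu$ and $u_1,\dots,u_m\sim\mu$, all independently. Player $p$ receives the label $\lambda_p(h)$ and the sequence of values $(u_j)_{j\in\sigma_p(h)}$, without the indices $j$. The verifier accepts if $V(h,u,a)=1$.
\end{definition}

The header may correlate the players' labels in any way, so every single game has a pattern. The point of the definition is that one pattern describes an infinite family of games, since $\Sigma$, $\mu$ and $V$ are unrestricted. One example is the family of tests that send overlapping tuples of bounded length, in random order, to several players. Another is any fixed question distribution, such as that of GHZ, combined with questions on the forehead over arbitrarily large alphabets.

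\subsection{Our Main Results}

\begin{theorem}\label{thm:pattern}
For every pattern $\Pi$, every $s\ge1$ and every $\eps\in(0,1]$, there is $c=c(\Pi,s,\eps)>0$ with the following property. If $\cG$ has pattern $\Pi$, answer length $s$ and value at most $1-\eps$, then $\val(\cG^{\otimes n})\le e^{-cn}$ for all $n\ge1$.
\end{theorem}

The case $|\Sigma|=1$ is Gemini's theorem, which we use in the proof. For source games we do not need that theorem, and we obtain an explicit polynomial rate and a concentration bound.

\begin{theorem}\label{thm:source}
For all $m,r\ge1$ there is $c_{m,r}>0$ with the following property. Let $\cG$ be a source game with $m$ sources, rank $r$ and answer length $s$, and let $\eps\in(0,1]$. For every strategy for $n$ parallel copies of $\cG$,
\[
\Pr\Big[\text{the total payoff is at least }(\val(\cG)+\eps)\,n\Big]
\le\exp\Big(-c_{m,r}\,\eps^2\,(\eps^2/s)^{m2^r}\,n\Big).
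\]
In particular, if $\val(\cG)\le1-\eps$, then the right-hand side bounds $\val(\cG^{\otimes n})$.
\end{theorem}

For forehead games the exponent $m2^r$ equals $k2^{k-1}$. Since~\eqref{eq:raz} is linear in $1/s$, one might expect this exponent to be an artifact of the proof. Our last theorem shows that it has to grow exponentially.

\begin{theorem}\label{thm:lower}
Let $k\ge7$ and $t=\lfloor(k-2)/5\rfloor$. There is $\eps_k>0$ such that, for every sufficiently large $s$, some $k$-player forehead game $\cG$ with answer length $s$ satisfies
\[
\val(\cG)\le1-\eps_k\qquad\text{and}\qquad\val(\cG^{\otimes n})\ge\tfrac12\quad\text{for }n=\big\lfloor s^{2^t/5}\big\rfloor .
\]
\end{theorem}

Fix $k\ge7$ and $\eps\le\eps_k$, and let $s$ grow. By Theorems~\ref{thm:source} and~\ref{thm:lower}, the number of repetitions needed to bring every forehead game of value at most $1-\eps$ below value $1/2$ lies between $s^{2^t/5}$ and $O(s^{k2^{k-1}})$. In this sense it is $s^{2^{\Theta(k)}}$. Theorem~\ref{thm:source} also survives a linear amount of communication and a bounded amount of dependence between the sources. See Corollaries~\ref{cor:comm} and~\ref{cor:dense}.

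\subsection{Discussion of Independence and of the Remaining Cases}

Gemini's counterexample shows that some restriction on the question distribution is needed in Theorem~\ref{thm:pattern}. Our restriction is that all correlation between the questions comes from the bounded header or from shared independent variables. We do not obtain a classification of the distributions for which a bound like~\eqref{eq:raz} holds. In particular, we do not cover the questions $x+y+z=0$ over groups of growing size.

Two other natural problems are not resolved here. The first is whether, for fixed $k$, the rate of an arbitrary game is at least inverse polynomial in its size. The second concerns entangled players. All strategies in this paper are classical, and the proofs use this.

\section{Overview of the Proofs}\label{sec:overview}

\subsection{Step 1: From Repetition to a Random Subgame}

Draw $M$ independent copies of each source, and let $\cG[U]$ be the game restricted to the resulting grid $U$. A strategy for $\cG^{\otimes n}$ that wins with probability $\alpha$ wins on all $M^m$ points of a random grid with probability at least $\alpha^{M^m}$. When this happens, each of the $n$ coordinates displays a perfect strategy for its own subgame, and these $n$ subgames are independent. So it suffices to show that $\cG[U]$ has no perfect strategy with noticeable probability.

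This step is an instance of the conditioning and cloning arguments of~\cite{HHR16,BM26,Gem26}. The difference lies in the choice of $M$. Those arguments make the cloned structure large enough to account for every question, so its size grows with the game. We take $M$ independent of the number of questions, so that the grid typically misses almost all of them.

\subsection{Step 2: Sampling Does Not Increase the Value}

We show that $\E\,\val(\cG[U])\le\val(\cG)+\eps$ for some $M$ polynomial in $s/\eps$ (Lemma~\ref{lem:sampling}). When every player sees one source, this is the subsampling theorem for dense constraint systems and free games~\cite{AFKK03,AIM14}. When players see several sources, it is a statement of the kind studied in nondeterministic property testing~\cite{LV13,KM15}. We give a direct proof with the bounds that we need.

The difficulty is that a strategy for $\cG[U]$ may depend on all of $U$. To turn it into a strategy for $\cG$, we attach a hidden variable $X_T$ to each set $T$ of sources. It records the answers given when the sources in $T$ take their actual values and the others take reference values. The players who see all the sources in $T$ can sample $X_T$ together, given the variables attached to the proper subsets of $T$. This is the shape of the Aldous--Hoover representation of exchangeable arrays~\cite{Ald81,Hoo79}.

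The procedure is accurate if the variables $X_T$ are nearly conditionally independent. We obtain this from the entropy-decrement argument used in correlation rounding and de Finetti theorems~\cite{RT12,BH13}. We record only a sparse family of \emph{admissible} answers, chosen so that the number of references merely squares when $|T|$ decreases by one. This is the origin of the exponent $2^r$.

\subsection{Step 3: Patterns}

For a general pattern we reveal a sample of bounded size in every coordinate. Each coordinate then becomes one of boundedly many finite games. By Step 2, a constant fraction of these games have value less than $1$, and Gemini's theorem applies to each of them with a uniform constant.

\subsection{Step 4: The Lower Bound}

We start with a game in the style of Feige and Verbitsky~\cite{FV02}. It has answers of length polynomial in $n$, and $n$ repetitions do not bring its value below $1/2$. We then shorten the answers. The counterexample of~\cite{Gem26} also combines the Feige--Verbitsky idea with answer reduction, but we are allowed only independent sources.

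The sum-check protocol~\cite{LFKN92} and the axis-parallel line test~\cite{BFL91,AS98,PS94} have the required form, since each prover sees a subset of independent field elements. With five new sources they reduce the answer length to about its square root. They also preserve the algebraic form of the predicate, so the reduction can be iterated, as in proof composition~\cite{AS98}.

\section{Preliminaries}\label{sec:prelim}

\subsection{General Notation}

We write $[n]=\{1,\dots,n\}$. Shared randomness does not increase the value of a game, so we use it freely when constructing strategies. The verifier's predicate may depend on random choices that no player sees. To put such a game in the standard form, where the predicate depends only on questions and answers, add a player who sees these choices and has only one possible answer. This changes neither the value nor the repeated values.

Entropy $H$, mutual information $I$ and relative entropy $D$ use natural logarithms. We use Pinsker's inequality, which bounds the total variation distance between $P$ and $Q$ by $\sqrt{D(P\|Q)/2}$. We also use Hoeffding's lemma: if $X\in[0,1]$, then $\E e^{\theta X}\le\exp(\theta\,\E X+\theta^2/8)$.

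\subsection{Two Known Theorems}

The first is used only for Theorem~\ref{thm:pattern}.

\begin{fact}[\cite{Gem26}; {\cite[Theorem 1.1]{Mit26}}]\label{fact:gemini}
For every finite game $\cG$ with at least two players and $\val(\cG)<1$, there is $c>0$ such that $\val(\cG^{\otimes n})\le e^{-cn}$ for all $n\ge1$.
\end{fact}

The second is used only for Theorem~\ref{thm:lower}. It is a consequence of the bivariate testing theorem of Polishchuk and Spielman. The distance between two functions on $\F^2$ is the fraction of points where they differ.

\begin{fact}[\cite{PS94}]\label{fact:ps}
Let $\F$ be a finite field with $|\F|>4h$, and let $F,G\colon\F^2\to\F$. Suppose that $F(a,\cdot)$ is a polynomial of degree less than $h$ for every $a$, and that $G(\cdot,b)$ is a polynomial of degree less than $h$ for every $b$. If $F$ and $G$ have distance $\delta<1/16$, then $F$ is within distance $2\delta$ of a polynomial of degree less than $h$ in each variable.
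\end{fact}

\subsection{The Box Inequality}

The following inequality is standard.

\begin{lemma}\label{lem:box}
Let $v_1,\dots,v_m$ be independent, and let $v_j^1,\dots,v_j^M$ be independent copies of $v_j$, all mutually independent. For every $\phi\ge0$,
\[
\E\prod_{t\in[M]^m}\phi(v_1^{t_1},\dots,v_m^{t_m})\ \ge\ \big(\E\,\phi(v_1,\dots,v_m)\big)^{M^m}.
\]
\end{lemma}

\begin{proof}
Let $\phi_j=\prod_{t\in[M]^j}\phi(v_1^{t_1},\dots,v_j^{t_j},v_{j+1},\dots,v_m)$. Condition on all the variables that do not come from the $j$-th source. Then $\phi_j$ is a product of $M$ independent factors, each distributed as $\phi_{j-1}$. By Jensen's inequality, $\E\phi_j\ge(\E\phi_{j-1})^M$. Apply this for $j=1,\dots,m$.
\end{proof}

\section{The Sampling Lemma}\label{sec:sampling}

Let $\cG$ be a source game with $m$ sources, rank $r$ and answer length $s$. Let $J=\{0,1,\dots,M-1\}$. A \emph{sample of size $M$} is a family $U=(u_j^t)_{j\in[m],\,t\in J}$ of independent variables with $u_j^t\sim\mu_j$.

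For a fixed sample $U$, the game $\cG[U]$ is defined as follows. The verifier draws $t\in J^m$ uniformly and sends $t_{S_p}$ to player $p$. The answers $a$ earn the payoff $w((u_1^{t_1},\dots,u_m^{t_m}),a)$. Note that $U$ is part of the description of the game, so a strategy may depend on all of it.

\begin{lemma}[Sampling]\label{lem:sampling}
Let $\eps\in(0,1]$, $K=\lceil 2^{m+r}\,r!\,s/\eps^2\rceil$ and $M=2K^{2^r}$. For a random sample $U$ of size $M$,
\[
\E\,\val(\cG[U])\le\val(\cG)+\eps .
\]
\end{lemma}

The rest of this section proves the lemma.

\subsection{Symmetrizing the Strategy}

A \emph{cell} is a pair $(p,t)$ with $t\in J^{S_p}$. A deterministic strategy for $\cG[U]$ assigns an answer $a_p(t)\in A_p$ to every cell.

Draw a sample and choose an optimal strategy for it. Then, independently for each source $j$, apply a uniformly random permutation of $J$ to the indices of that source, both in the sample and in the strategy. We obtain a random pair $(U,a)$ with three properties.
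\begin{enumerate}
\item $U$ is distributed as a sample of size $M$.
\item The law of $(U,a)$ is invariant under permuting the indices of each source separately.
\item Write $u^0=(u_1^0,\dots,u_m^0)$ and $a^0=(a_p(0,\dots,0))_p$. Then $\E\,w(u^0,a^0)=\E\,\val(\cG[U])$.
\end{enumerate}
Our goal is a strategy for $\cG$ whose questions and answers have nearly the law of $(u^0,a^0)$. The index $0$ will represent the actual value of a source, and the other indices will serve as references.

\subsection{Admissible Cells}

A \emph{reference system} $R$ is a chain $R_0\supseteq R_1\supseteq\dots\supseteq R_{r-1}$ of nonempty subsets of $J\setminus\{0\}$. The \emph{root} of a cell $(p,t)$ is the set $Z(t)=\{j\in S_p:t_j=0\}$.

\begin{definition}
A cell $(p,t)$ is \emph{admissible} for $R$ if
\begin{equation}\label{eq:adm}
\big|\{j\in S_p:t_j\notin R_h\}\big|\le\max\big(h,|Z(t)|\big)\qquad\text{for }h=0,\dots,r-1 .
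\end{equation}
\end{definition}

Coordinates in the root lie outside every $R_h$. So for $h\le|Z(t)|$, condition~\eqref{eq:adm} says that all nonzero indices of the cell lie in $R_h$. In particular, an admissible cell uses only indices from $R_0\cup\{0\}$. The all-zero cell of each player is admissible.

\begin{lemma}\label{lem:count}
Let $T\subseteq[m]$ have size $l\le r$. The set of admissible cells with root $T$ depends only on $R_l,\dots,R_{r-1}$. Each player has at most $r!\prod_{h=l}^{r-1}|R_h|$ such cells.
\end{lemma}

\begin{proof}
If $l=r$, such a cell has no nonzero index, and both claims are clear. If $l<r$, condition~\eqref{eq:adm} for $h=l$ implies it for all $h<l$. This proves the first claim.

For the second claim, list the nonzero coordinates of the cell in increasing order of the largest $h$ such that $t_j\in R_h$. There are at most $r-l$ of them. The index of the $i$-th one lies in $R_{l+i-1}$. Otherwise the first $i$ of them and the $l$ coordinates of the root would all lie outside $R_{l+i-1}$, which contradicts~\eqref{eq:adm}. There are at most $r!$ possible orders, and the bound follows.
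\end{proof}

The definition is designed for the following closure property. Given $R$, a level $l\in[r]$ and an index $*\in J\setminus(R_0\cup\{0\})$, let $R^+$ be the reference system obtained by adding $*$ to each of $R_0,\dots,R_{l-1}$.

\begin{lemma}\label{lem:replace}
Let $(p,t)$ be admissible for $R$, with $|Z(t)|\le l$. Let $t'$ be obtained from $t$ by replacing some of its zeros with $*$. Then $(p,t')$ is admissible for $R^+$.
\end{lemma}

\begin{proof}
Suppose that $d$ zeros are replaced, so that $|Z(t')|=|Z(t)|-d$. For $h<l$, the left-hand side of~\eqref{eq:adm} decreases by $d$, and
\[
\max(h,|Z(t)|)-d\le\max(h,|Z(t')|).
\]
For $h\ge l$, the left-hand side does not change, and it was at most $\max(h,|Z(t)|)=h$.
\end{proof}

\subsection{Approximate Conditional Independence}

Fix a reference system $R$. For each $T\subseteq[m]$ with $|T|\le r$, let $X_T$ be the list of answers in the admissible cells with root $T$. In the case $T=\emptyset$, we also include in $X_\emptyset$ the reference values $(u_j^t)_{j\in[m],\,t\in R_0}$. Define
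\[
Y_T=\big(u^0_T,\ (X_{T'})_{T'\subsetneq T}\big),
\qquad
W_T=\big(u^0,\ (X_{T'})_{|T'|\le|T|,\ T'\ne T}\big).
\]
The variable $Y_T$ is what the players will know when they sample $X_T$. It is a function of $W_T$, which contains everything sampled before $X_T$.

\begin{lemma}\label{lem:indep}
There is a reference system for which $\sum_{|T|\le r}I(X_T;W_T\mid Y_T)\le\eps^2$.
\end{lemma}

\begin{proof}
Let $\eta=\eps^2/2^m$, and put $L_h=K^{2^{r-1-h}}$ for $h=-1,0,\dots,r-1$. Then
\[
L_{l-1}=K\prod_{h=l}^{r-1}L_h\qquad(0\le l\le r).
\]
Choose $d_h\in[L_h]$ uniformly and independently for $h=0,\dots,r-1$, and let
\[
R_h=[\,d_h+d_{h+1}+\dots+d_{r-1}\,].
\]
Since $K\ge2$, we have $|R_h|\le2L_h$. Hence $|R_0|\le L_{-1}=M/2$, and $J$ contains at least $L_{-1}\ge4$ indices outside $R_0$.

Let $|T|=l$. By Lemma~\ref{lem:count}, the answers listed in $X_T$ have entropy at most
\begin{equation}\label{eq:entropy}
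s\,r!\,2^r\prod_{h=l}^{r-1}L_h=\frac{s\,r!\,2^r}{K}\,L_{l-1}\le\eta L_{l-1}.
\end{equation}
We show that $I(X_T;W_T\mid Y_T)$, computed for fixed $R$, is at most $\eta$ on average over $R$. Summing over the at most $2^m$ sets $T$ then proves the lemma.

\medskip\noindent\emph{The case $T=\emptyset$.}
Here $Y_T$ is empty and $W_T=u^0$. Write $X_\emptyset=(\Lambda,B)$, where $\Lambda$ lists the reference values and $B$ lists the answers. The tuples $u^t=(u_1^t,\dots,u_m^t)$ with $t\in J\setminus R_0$ are independent of each other and of $\Lambda$. Therefore
\[
\sum_{t\in J\setminus R_0}I(u^t;B\mid\Lambda)\le I\big((u^t)_{t\in J\setminus R_0};B\mid\Lambda\big)\le H(B)\le\eta L_{-1}.
\]
By symmetry, all the terms on the left are equal, and there are at least $L_{-1}$ of them. Thus $I(u^0;X_\emptyset)=I(u^0;B\mid\Lambda)\le\eta$.

\medskip\noindent\emph{The case $l=|T|\ge1$.}
Choose an index $*\in J\setminus(R_0\cup\{0\})$ and form $R^+$ as above. Let $Y_T^+$ be the variable $Y_T$ defined with respect to $R^+$. By Lemma~\ref{lem:count}, $X_T$ is the same variable for $R$ and for $R^+$.

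Exchange the indices $0$ and $*$ in every source $j\notin T$. This preserves the law of $(U,a)$. It fixes every cell listed in $X_T$, because those cells use neither $0$ nor $*$ outside $T$. It turns $W_T$ into a variable $W'$. We claim that $W'$ is a function of $Y_T^+$, and check this for each part of $W_T$.
\begin{itemize}
\item The values $u_T^0$ and the reference values are unchanged, and they appear in $Y_T^+$.
\item A value $u_j^0$ with $j\notin T$ becomes $u_j^*$, which is a reference value for $R^+$.
\item An admissible cell with root $T'$, where $|T'|\le l$ and $T'\ne T$, becomes a cell with root $T'\cap T\subsetneq T$. By Lemma~\ref{lem:replace}, this cell is admissible for $R^+$.
\end{itemize}
It follows that $H(X_T\mid W_T)=H(X_T\mid W')\ge H(X_T\mid Y_T^+)$. Hence
\begin{equation}\label{eq:decrement}
I(X_T;W_T\mid Y_T)\le H(X_T\mid Y_T)-H(X_T\mid Y_T^+).
\end{equation}

By symmetry, $H(X_T\mid Y_T)$ depends on the reference system only through the sizes $|R_h|$. Fix every $d_h$ except $d_{l-1}$, and denote this conditional entropy by $f(d_{l-1})$. Increasing $d_{l-1}$ by one increases each of $|R_0|,\dots,|R_{l-1}|$ by one and leaves the other sizes unchanged. So the right-hand side of~\eqref{eq:decrement} equals $f(d_{l-1})-f(d_{l-1}+1)$. Its average over $d_{l-1}\in[L_{l-1}]$ telescopes to
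\[
\frac{f(1)-f(L_{l-1}+1)}{L_{l-1}}\le\frac{H(X_T)}{L_{l-1}}\le\eta,
\]
where the last step is~\eqref{eq:entropy}.
\end{proof}

\subsection{Constructing the Strategy}

\begin{proof}[Proof of Lemma~\ref{lem:sampling}]
Fix the reference system from Lemma~\ref{lem:indep}, and let $P$ be the law of $(u^0,(X_T)_{|T|\le r})$. For each $T$, choose a function $\psi_T$ such that $\psi_T(y,\omega)$ has the law of $X_T$ given $Y_T=y$ when $\omega$ is uniform in $[0,1]$. Define it arbitrarily when $y$ has probability zero.

The players of $\cG$ share independent uniform variables $\omega_T$. Given the actual sources $u$, define recursively, in order of increasing $|T|$,
\[
\widetilde X_T=\psi_T\Big(\big(u_T,(\widetilde X_{T'})_{T'\subsetneq T}\big),\ \omega_T\Big).
\]
The variable $\widetilde X_T$ depends only on $u_T$ and on the shared randomness. So player $p$ can compute $\widetilde X_{S_p}$, and answers with its entry for the cell $(p,(0,\dots,0))$.

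Let $Q$ be the law of $(u,(\widetilde X_T)_T)$. The sources have the same law under $P$ and $Q$. Order the sets $T$ by size. The variables preceding $X_T$, including the sources, determine $Y_T$ and are determined by $W_T$. The chain rule therefore gives
\[
D(P\|Q)=\sum_T I\big(X_T;\text{preceding variables}\mid Y_T\big)\le\sum_T I(X_T;W_T\mid Y_T)\le\eps^2 .
\]
By Pinsker's inequality, $P$ and $Q$ are within total variation distance $\eps$. The strategy therefore has expected payoff at least $\E\,w(u^0,a^0)-\eps=\E\,\val(\cG[U])-\eps$.
\end{proof}

\section{Repetition of Source Games}\label{sec:source}

\begin{proof}[Proof of Theorem~\ref{thm:source}]
Let $v=\val(\cG)$. Apply Lemma~\ref{lem:sampling} with error $\eps/2$. This gives
\[
M=2\big\lceil2^{m+r+2}\,r!\,s/\eps^2\big\rceil^{2^r}
\qquad\text{and}\qquad
\E\,\val(\cG[U])\le v+\eps/2 .
\]
Fix a deterministic strategy for $n$ copies of $\cG$. Let $\mathbf u_j\sim\mu_j^{\otimes n}$ list the $n$ values of source $j$. The vectors $\mathbf u_1,\dots,\mathbf u_m$ are independent. Let $S(\mathbf u_1,\dots,\mathbf u_m)$ be the total payoff of the strategy.

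Take $M$ independent copies $\mathbf u_j^t$, $t\in J$, of each vector $\mathbf u_j$. Their $i$-th coordinates form a sample $U_i$, and $U_1,\dots,U_n$ are independent. Fix all these copies and a coordinate $i$. Given $t_{S_p}$, let player $p$ return the $i$-th answer that the strategy gives on $(\mathbf u_j^{t_j})_{j\in S_p}$. This is a strategy for $\cG[U_i]$. Summing over $i$ gives
\[
\frac1{M^m}\sum_{t\in J^m}S(\mathbf u_1^{t_1},\dots,\mathbf u_m^{t_m})\le\sum_{i=1}^n\val(\cG[U_i]).
\]
Let $\theta=2\eps$. Apply Lemma~\ref{lem:box} to $\phi=\exp(\theta S/M^m)$, and then apply Hoeffding's lemma:
\[
\big(\E\,e^{\theta S/M^m}\big)^{M^m}\le\big(\E\,e^{\theta\,\val(\cG[U])}\big)^n
\le\exp\Big(n\big(\theta(v+\eps/2)+\theta^2/8\big)\Big).
\]
By Markov's inequality,
\[
\Pr\big[S\ge(v+\eps)n\big]\le\exp\Big(\frac{n}{M^m}\Big(-\frac{\theta\eps}2+\frac{\theta^2}8\Big)\Big)=\exp\Big(-\frac{\eps^2n}{2M^m}\Big).
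\]
Finally, $M^m\le C_{m,r}(s/\eps^2)^{m2^r}$ for a constant $C_{m,r}$.
\end{proof}

Write $\rho(\eps)=c_{m,r}\,\eps^2(\eps^2/s)^{m2^r}$ for the rate in Theorem~\ref{thm:source}. We may assume that $c_{m,r}\le1$.

\begin{corollary}[Communication]\label{cor:comm}
In the setting of Theorem~\ref{thm:source}, suppose that the players may write at most $b$ bits on a common blackboard before answering, in any number of rounds. Then the total payoff is at least $(\val(\cG)+\eps)n$ with probability at most $2^be^{-\rho(\eps)n}$.
\end{corollary}

\begin{proof}
Fix the randomness of the protocol. For each of the at most $2^b$ transcripts, consider the strategy in which the players answer as if that transcript had occurred. Whenever the protocol succeeds, one of these strategies succeeds. Apply Theorem~\ref{thm:source} and a union bound.
\end{proof}

\begin{corollary}[Weakly dependent sources]\label{cor:dense}
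Let $\cG$ be as in Theorem~\ref{thm:source}, except that the sources have a joint law $\mu$ with $\gamma\mu_0\le\mu\le\mu_0/\gamma$ for some product law $\mu_0$ and some $\gamma\in(0,1]$. If $\val(\cG)\le1-\eps$, then $\val(\cG^{\otimes n})\le\exp(-\gamma\rho(\gamma\eps)n/2)$.
\end{corollary}

\begin{proof}
The same game under $\mu_0$ has value at most $1-\gamma\eps$. As in the random restriction argument of~\cite{BBKLM25}, write $\mu=\gamma\mu_0+(1-\gamma)\mu_1$ and fix the coordinates drawn from $\mu_1$. The number $N$ of remaining coordinates is binomial with parameters $n$ and $\gamma$. Put $\rho=\rho(\gamma\eps)\le1$. Then
\[
\val(\cG^{\otimes n})\le\E\,e^{-\rho N}=\big(1-\gamma(1-e^{-\rho})\big)^n\le e^{-\gamma\rho n/2}.\qedhere
\]
\end{proof}

\section{Repetition of Games with a Fixed Pattern}\label{sec:pattern}

Let $\cG$ be as in Theorem~\ref{thm:pattern}. In this section, \emph{bounded} means bounded in terms of $\Pi$, $s$ and $\eps$ only.

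\subsection{An Auxiliary Source Game}

Lemma~\ref{lem:sampling} assumes that each player knows which sources they see. We reduce to this case by hashing the elements of $\Sigma$ into classes. Elements of large probability need separate treatment, because they may occur more than once among $u_1,\dots,u_m$.

Let $L=\lceil4m^2/\eps\rceil$. Call $z\in\Sigma$ \emph{heavy} if $\mu(z)\ge1/L$, and \emph{light} otherwise. The set $\Theta$ of heavy elements has size at most $L$.

Define a source game $\cG'$ with $L$ sources $v_1,\dots,v_L\sim\mu$ as follows. It has one player for each triple $(p,\lambda,\tau)$, where $p$ is a player of $\cG$, $\lambda$ is a possible label of $p$, and $\tau$ is a sequence of length at most $m$ over the disjoint union $[L]\sqcup\Theta$. This player sees the sources $v_l$ whose index $l$ occurs in $\tau$, and answers in $A_p$.

For a header $h$ and an injection $\kappa\colon[m]\to[L]$, let $\tau_p=\tau_p(h,\kappa,v)$ be obtained from $\sigma_p(h)$ by replacing each entry $j$ with $v_{\kappa(j)}$ if this element is heavy, and with $\kappa(j)$ otherwise. The payoff of $\cG'$ is
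\[
w(v,a)=\E_{h,\kappa}\ V\Big(h,\ (v_{\kappa(j)})_{j\in[m]},\ \big(a_{(p,\lambda_p(h),\tau_p)}\big)_p\Big),
\]
where $h\sim\nu$ and $\kappa$ is a uniformly random injection. The game $\cG'$ has rank $m$, and its number of players and answer length are bounded.

\begin{lemma}\label{lem:hash}
$\val(\cG')\le\val(\cG)+\eps/4$.
\end{lemma}

\begin{proof}
Fix a strategy for $\cG'$. The players of $\cG$ share a uniformly random function $\chi\colon\Sigma\to[L]$. Suppose that player $p$ receives a label $\lambda$ and a sequence of elements. The player forms $\tau$ by replacing each light element $z$ with $\chi(z)$, and answers as $(p,\lambda,\tau)$ would if $v_{\chi(z)}=z$ for each such $z$. If these assignments conflict, the answer is arbitrary.

For the analysis, let $\kappa(j)=\chi(u_j)$ when $u_j$ is light, and let $\kappa(j)$ be a fresh uniform element of $[L]$ otherwise. When $\kappa$ is injective, the verifier's decision equals the expression averaged in the definition of $w$, with $v_{\kappa(j)}=u_j$.

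Two of the $u_j$ are light and equal with probability at most $\binom m2/L$. Given any $u$ for which this does not happen, $\kappa$ is uniform on $[L]^m$, and it fails to be injective with probability at most $\binom m2/L$. So the law of $(h,u,\kappa)$ is within total variation distance $m^2/L\le\eps/4$ of the law in which $\kappa$ is an independent uniform injection. The lemma follows.
\end{proof}

\subsection{Revealing a Sample in Each Coordinate}

Let $M$ be the bounded sample size given by Lemma~\ref{lem:sampling} for $\cG'$ with error $\eps/4$. For a sample $U=(v_l^t)_{l\in[L],\,t\in J}$, define a game $\cG_U$ as follows. The verifier draws $h\sim\nu$, a uniform injection $\kappa\colon[m]\to[L]$, and a uniform $t\in J^L$. It sets
\[
u_j=v_{\kappa(j)}^{\,t_{\kappa(j)}}\qquad(j\in[m]),
\]
and continues as in $\cG$. The players receive labels and elements of $\Sigma$, and they do not receive $\kappa$ or $t$.

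\begin{lemma}\label{lem:revealed}
$\E\,\val(\cG_U)\le1-\eps/2$.
\end{lemma}

\begin{proof}
A strategy $(f_p)$ for $\cG_U$ gives a strategy for $\cG'[U]$. Player $(p,\lambda,\tau)$ replaces each entry $l\in[L]$ of $\tau$ with $v_l^{t_l}$, keeps the heavy entries, and applies $f_p$ to $\lambda$ and the resulting sequence. When $\tau=\tau_p$, this is exactly the question of player $p$ in $\cG_U$. So the two strategies have the same expected payoff, and $\val(\cG_U)\le\val(\cG'[U])$. Now apply Lemmas~\ref{lem:sampling} and~\ref{lem:hash}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pattern}]
Put $\cG_U$ in standard form by adding a player who sees $(h,\kappa,t)$ and has one possible answer. Up to renaming questions and answers, this game is determined by the sizes of the answer sets, the partition of the $LM$ positions of $U$ according to equal values, and the verifier's decision as a function of $(h,\kappa,t,a)$. Hence $\cG_U$ always belongs to a finite list of games that depends only on $\Pi$, $s$ and $\eps$. Let $B$ be the length of this list. By Fact~\ref{fact:gemini}, there is one constant $c_0>0$ that serves for all the games on the list with value less than $1$.

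By Lemma~\ref{lem:revealed}, $\val(\cG_U)<1$ with probability at least $\eps/2$. So the list contains a game $\mathcal H$ of value less than $1$ that occurs as $\cG_U$ with probability $q\ge\eps/(2B)$.

Let $U_1,\dots,U_n$ be independent samples. Since $\kappa$ is injective, the variables $u_1,\dots,u_m$ in $\cG_U$ are independent with law $\mu$ once we average over $U$. Therefore
\[
\val(\cG^{\otimes n})\le\E\,\val\big(\cG_{U_1}\otimes\dots\otimes\cG_{U_n}\big).
\]
Let $N$ be the number of coordinates $i$ for which $\cG_{U_i}$ is $\mathcal H$. Fix the verifier's choices in the other coordinates and ignore the tests there. This shows that the value on the right is at most $\val(\mathcal H^{\otimes N})\le e^{-c_0N}$. Thus
\[
\val(\cG^{\otimes n})\le\E\,e^{-c_0N}=\big(1-q(1-e^{-c_0})\big)^n\le\exp\Big(-\frac{\eps(1-e^{-c_0})}{2B}\,n\Big).\qedhere
\]
\end{proof}

\section{The Dependence on the Answer Length}\label{sec:lower}

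In this section we prove Theorem~\ref{thm:lower}. Call a source game \emph{quadratic} over a prime field $\F$ if every answer is a vector over $\F$ and, for each value of the sources, the verifier accepts exactly when the entries of the answers satisfy a given finite system of polynomial equations of degree at most $2$. The \emph{width} of such a game is the total number of entries in the answers.

\subsection{A Game with Long Answers}

\begin{lemma}\label{lem:base}
Let $n$ be sufficiently large, let $N=n^4$, and let $\F$ be a prime field with $|\F|>2N$. There is a quadratic game $\cG$ over $\F$ with two sources, three players and width at most $3N$ such that $\val(\cG)\le3/4$ and $\val(\cG^{\otimes n})\ge1/2$.
\end{lemma}

\begin{proof}
For a matrix $R\in\{0,1\}^{N\times N}$ and sets $A,B\subseteq[N]$, let $R(A,B)=\sum_{a\in A,\,b\in B}R_{ab}$. We choose $R$ and a bit $\theta$ below.

The sources are uniform elements $x,y\in[N]$. The first player sees $x$ and names a set $A$. The second sees $y$ and names a set $B$. They win if
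\begin{equation}\label{eq:base}
x\in A,\qquad y\in B,\qquad |A|,|B|\le n,\qquad R(A,B)\equiv\theta\pmod2 .
\end{equation}
To make this game quadratic, let the sets be given by their indicator vectors $\alpha,\beta\in\F^N$. Add a third player, who sees $x$ and $y$ and supplies $\gamma,\gamma'\in\F^n$ and $\delta\in\F^{n^2}$. The equations say that every entry $e$ of every answer satisfies $e^2=e$, that $\alpha_x=\beta_y=1$, and that
\[
\sum_a\alpha_a=\sum_i\gamma_i,\qquad
\sum_b\beta_b=\sum_i\gamma_i',\qquad
\sum_{a,b}R_{ab}\alpha_a\beta_b=\theta+2\sum_i\delta_i .
\]
Since $|\F|>2N$, the first two equations hold over the integers, and then so does the third. So the third player can satisfy the system exactly when~\eqref{eq:base} holds.

\medskip\noindent\emph{Choice of $R$.}
In bounding the value, we may assume that the answers $A_x$ and $B_y$ always satisfy the first three conditions of~\eqref{eq:base}. There are at most $N^{2nN}=\exp(8n^5\ln n)$ such strategies. Fix one of them, choose $R$ uniformly at random, and put $Z_{xy}=(-1)^{R(A_x,B_y)}$.

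Join two distinct elements $x,x'$ if $x\in A_{x'}$ or $x'\in A_x$. Every subgraph of this graph has average degree at most $2n-2$, so $[N]$ can be partitioned into $2n$ independent sets. Partition $[N]$ in the same way for the sets $B_y$.

Let $P$ and $P'$ be parts of the two partitions. For $(x,y)\in P\times P'$, the entry $R_{xy}$ occurs in $Z_{xy}$ and in no other sign indexed by $P\times P'$. So these signs are independent and uniform. H\"older's inequality over the $4n^2$ pairs $(P,P')$ gives
\[
\E\exp\Big(\lambda\sum_{x,y}Z_{xy}\Big)\le\exp(2n^2\lambda^2N^2)\qquad\text{for all real }\lambda .
\]
Taking $\lambda=\pm1/(8n^2)$, we obtain
\[
\Pr\Big[\Big|\sum_{x,y}Z_{xy}\Big|\ge N^2/2\Big]\le2\exp\big(-N^2/(32n^2)\big)=2\exp(-n^6/32).
\]
By a union bound over the strategies, for large $n$ some matrix $R$ gives $\val(\cG)\le3/4$ for both choices of $\theta$.

\medskip\noindent\emph{Choice of $\theta$.}
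In the repeated game, let the first two players answer $A=\{x_1,\dots,x_n\}$ and $B=\{y_1,\dots,y_n\}$ in every coordinate. The third player knows both sets. All $n$ copies are won whenever $R(A,B)\equiv\theta\pmod 2$. Let $\theta$ be the more likely parity.
\end{proof}

\subsection{Taking the Square Root of the Width}

\begin{lemma}\label{lem:reduce}
Let $\cG$ be a quadratic game over $\F$ with $m$ sources, $q$ players and width $\ell$, and suppose that $\val(\cG)\le1-\eps$. Let $h=\lceil\sqrt\ell\,\rceil$ and assume that $|\F|\ge100h$. Then there is a quadratic game $\cG'$ over $\F$ with $m+5$ sources, at most $7q$ players and width at most $11qh$ such that
\[
\val(\cG')\le1-\frac{\eps}{16q}
\qquad\text{and}\qquad
\val(\cG'^{\otimes n})\ge\val(\cG^{\otimes n})\quad\text{for all }n.
\]
One of the sources of $\cG'$ is seen by no player.
\end{lemma}

\begin{proof}
Fix $H\subseteq\F$ of size $h$. For each player $p\in[q]$, assign distinct points of $H^2$ to the entries of that player's answer. We say that a polynomial $P_p(X,Y)$, of degree less than $h$ in each variable, \emph{encodes} the answer formed by its values at these points. Every answer has an encoding. Put $P_0=1$.

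By adding trivial equations, we may assume that the verifier of $\cG$ always checks the same number $E$ of equations, $e_1=\dots=e_E=0$. Fix the sources $u$ of $\cG$ and a vector $\xi\in\F^E$. Since the equations have degree at most $2$, there are coefficients $Q_{pp'}(z)$, depending only on $u$ and $\xi$, such that
\[
\sum_{i=1}^E\xi_ie_i=\sum_{z\in H^4}\ \sum_{p,p'=0}^qQ_{pp'}(z)\,P_p(z_1,z_2)\,P_{p'}(z_3,z_4)
\]
for all choices of $P_1,\dots,P_q$. Here the left-hand side is evaluated at the encoded answers. Extend each $Q_{pp'}$ to a polynomial of degree less than $h$ in each of its four variables, and let
\[
\Phi(z)=\sum_{p,p'=0}^qQ_{pp'}(z)\,P_p(z_1,z_2)\,P_{p'}(z_3,z_4).
\]
This polynomial has degree less than $2h$ in each variable.

\medskip\noindent\emph{The game $\cG'$.}
The five new sources are a uniform vector $\xi\in\F^E$ and uniform elements $r_1,r_2,r_3,r_4\in\F$. Every new player answers with the coefficients of a univariate polynomial. For each $p\in[q]$ there are three \emph{line players}, whose polynomials have degree less than $h$.
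\begin{center}
\begin{tabular}{c|c|c}
view & answer & intended answer\\\hline
$u_{S_p},\ r_1$ & $f_p$ & $P_p(r_1,\cdot)$\\
$u_{S_p},\ r_3$ & $f_p'$ & $P_p(r_3,\cdot)$\\
$u_{S_p},\ r_2$ & $g_p$ & $P_p(\cdot,r_2)$
\end{tabular}
\end{center}
There are also four \emph{sum players}. The $j$-th of them sees $u$, $\xi$ and $r_1,\dots,r_{j-1}$, and returns a polynomial $\varphi_j$ of degree less than $2h$. The intended answer is
\[
\varphi_j(Z)=\sum_{z_{j+1},\dots,z_4\in H}\Phi(r_1,\dots,r_{j-1},Z,z_{j+1},\dots,z_4).
\]
Put $f_0=f_0'=1$. The verifier checks that
\begin{gather}
f_p(r_2)=g_p(r_1),\qquad f_p'(r_2)=g_p(r_3)\qquad(p\in[q]),\label{eq:lines}\\
\sum_{z\in H}\varphi_1(z)=0,\qquad\sum_{z\in H}\varphi_{j+1}(z)=\varphi_j(r_j)\qquad(j=1,2,3),\label{eq:sums}\\
\varphi_4(r_4)=\sum_{p,p'=0}^qQ_{pp'}(r_1,r_2,r_3,r_4)\,f_p(r_2)\,f'_{p'}(r_4).\label{eq:final}
\end{gather}
These equations have degree at most $2$ in the answers. There are $3q+4\le7q$ players, the width is $3qh+8h\le11qh$, and no player sees $r_4$.

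\medskip\noindent\emph{Completeness under repetition.}
Fix a strategy for $\cG^{\otimes n}$. In $\cG'^{\otimes n}$, a line player for $p$ sees all $n$ questions of player $p$, and a sum player sees all the original sources in all $n$ coordinates. So each new player can compute the original answers that they need, encode them by a fixed rule, and give the intended answer in every coordinate. Every coordinate that the original strategy wins is won.

\medskip\noindent\emph{Soundness.}
Fix a deterministic strategy for $\cG'$. For a given view $u_{S_p}$, define three functions on $\F^2$:
\begin{itemize}
\item $F_p(a,b)$ is the value at $b$ of the answer $f_p$ given when $r_1=a$;
\item $F'_p(a,b)$ is the value at $b$ of the answer $f'_p$ given when $r_3=a$;
\item $G_p(a,b)$ is the value at $a$ of the answer $g_p$ given when $r_2=b$.
\end{itemize}
Among the polynomials of degree less than $h$ in each variable, let $P_p$ be one closest to $F_p$. It depends only on $u_{S_p}$, so the encoded answers form a strategy for $\cG$. This strategy loses with probability at least $\eps$.

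Fix a value $u$ on which it loses, and let $\delta$ be the rejection probability of $\cG'$ given $u$. It suffices to prove that $\delta\ge1/(16q)$, so we may assume that $\delta<1/16$.

By~\eqref{eq:lines}, both $F_p$ and $F_p'$ are within distance $\delta$ of $G_p$. By Fact~\ref{fact:ps}, $F_p$ is within distance $2\delta$ of $P_p$. Hence $F_p'$ is within distance $4\delta$ of $P_p$. So, except with probability $6q\delta$, the right-hand side of~\eqref{eq:final} equals $\Phi(r_1,r_2,r_3,r_4)$.

The polynomials $P_p$ do not depend on $\xi$, and some $e_i$ is nonzero. Thus $\sum_{z\in H^4}\Phi(z)\ne0$ except with probability $1/|\F|$. Suppose that this sum is nonzero, that~\eqref{eq:sums} holds, and that $\varphi_4(r_4)=\Phi(r_1,r_2,r_3,r_4)$. Then $\varphi_1$ differs from its intended polynomial. Let $j$ be the last index for which $\varphi_j$ differs from its intended polynomial. The two polynomials must agree at $r_j$. Both have degree less than $2h$, and both are determined by $u,\xi,r_1,\dots,r_{j-1}$. For each $j$, the probability that they differ and agree at $r_j$ is therefore at most $2h/|\F|$. Altogether,
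\[
1-\delta\le6q\delta+\frac{8h+1}{|\F|}\le6q\delta+0.09 .
\]
This gives $\delta\ge0.91/(6q+1)\ge1/(16q)$.
\end{proof}

\subsection{Moving the Sources to the Foreheads}

\begin{lemma}\label{lem:forehead}
Let $\cG$ be a source game with $k\ge2$ sources, $q$ players, answer length $s$ and value at most $1-\eps$. Suppose that no player sees all the sources. Then there is a $k$-player forehead game $\cG'$ with answer length $ks$ such that
\[
\val(\cG')\le1-\frac{\eps}{2kq+1}
\qquad\text{and}\qquad
\val(\cG'^{\otimes n})\ge\val(\cG^{\otimes n})\quad\text{for all }n.
\]
\end{lemma}

\begin{proof}
Forehead player $j$ answers on behalf of every original player $p$ with $j\notin S_p$. The verifier checks that all answers given on behalf of the same player agree, and that these answers win $\cG$. Player $j$ sees $u_{S_p}$ whenever $j\notin S_p$, which gives the claim about repetition.

Suppose that a strategy for $\cG'$ is rejected with probability $\delta$. For each $p$, let $f_p(u)$ be the answer given on behalf of $p$ by one fixed forehead player. For every $j\notin S_p$, the function $f_p$ agrees, except with probability $\delta$, with a function that does not depend on $u_j$. So resampling $u_j$ changes $f_p$ with probability at most $2\delta$.

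Let $u'$ be an independent copy of the sources. Replacing the coordinates outside $S_p$ one at a time gives
\[
\Pr\big[f_p(u)\ne f_p(u_{S_p},u'_{[k]\setminus S_p})\big]\le2k\delta .
\]
With $u'$ as shared randomness, the answers $f_p(u_{S_p},u'_{[k]\setminus S_p})$ form a strategy for $\cG$. It loses with probability at most $\delta+2kq\delta$, which must be at least $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $n=\lfloor s^{2^t/5}\rfloor$ and $N=n^4$. Choose a prime field with $100N\le|\F|\le200N$. Start with the game of Lemma~\ref{lem:base}, and apply Lemma~\ref{lem:reduce} a total of $t$ times. For large $s$, the hypothesis $|\F|\ge100h$ holds at every step.

The resulting game has $2+5t\le k$ sources, at most $3\cdot7^t$ players, and width at most $C_tN^{1/2^t}$ for a constant $C_t$. Its value is bounded away from $1$ in terms of $t$ alone, and its $n$-fold repetition has value at least $1/2$. Since $t\ge1$, one of its sources is seen by no player.

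Add constant sources until there are exactly $k$, and apply Lemma~\ref{lem:forehead}. We obtain a forehead game $\cG$ with $\val(\cG)\le1-\eps_k$ and $\val(\cG^{\otimes n})\ge1/2$, where $\eps_k>0$ depends only on $k$. For large $s$, its answer length is at most
\[
k\,C_t\,n^{4/2^t}\log_2(200n^4)\le n^{5/2^t}\le s.\qedhere
\]
\end{proof}

\end{document}
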